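\documentclass[11pt]{article}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.1cm,2.1cm}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\CP}{\operatorname{CP}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\dd}{\,\mathrm{d}}

\title{The phase transition for light trees in the mean-field model of distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

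\begin{abstract}
Put independent exponential weights of mean $n$ on the edges of the complete graph with $n$ vertices, and let $M_n(c)$ be the size of the largest tree whose average weight is at most $c$. Aldous showed that $M_n(c)$ becomes linear in $n$ at a critical value, estimated to be $0.263$, and predicted that the density of the tree then grows quadratically. We prove that the critical value is exactly $1/4$ and that the transition is of \emph{infinite order}: at $c=1/4+\eps$ the density is $\exp(-(K+o(1))/\sqrt{\eps})$ for an explicit constant $K$. We also show that $M_n(1/4)$ is of order $(\ln n)^3$, and that polynomial sizes appear at $c=1/4+K^2/(\ln n)^2$. Our starting point is to treat the problem as a parking process on a random tree.
\end{abstract}

\section{Introduction}

Percolation of averages was introduced by Aldous \cite{A98,A05}. In ordinary percolation one looks for a large connected structure whose edges are all light. Here they only need to be light on average. In the mean-field model of distance, the question has been asked for paths and for trees. For paths the critical value is $1/e$ and comes from a first moment computation \cite{A05}. Ding \cite{D13} found the size $(\ln n)^3$ of the longest critical path and the width $(\ln n)^{-2}$ of the critical window. Ding and Goswami \cite{DG15} then proved that the density at $1/e+\eps$ lies between $e^{-C/\sqrt{\eps}}$ and $e^{-C'/\sqrt{\eps}}$ for two constants $C,C'>0$. See also \cite{DSW,MW13} for cycles.

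Much less is known about trees. Aldous \cite{A98} proved that there is a critical value in $[e^{-2},e^{-1}]$ and characterized it through a distributional equation, whose numerical study gave the estimate $0.263$, see also \cite{AB05}. Using the cavity method, he predicted in \cite{A05} that the density of the largest tree vanishes at the critical value with exponent $2$. To the best of our knowledge, both the location and the nature of this transition have remained open.

In this work we answer these two questions. The key idea is borrowed from the proof by Contat \cite{C22} of the sharpness of the phase transition for parking on random trees. There, the generating function of the flux of cars lies on an analytic curve, and the subcritical phase is understood by following it through a \emph{double point} of this curve. In our model such a double point is forced by positivity, and this locates the transition (Theorem \ref{thm:PT}). At criticality it degenerates into a cusp, whose deformations govern the near-critical regime (Theorems \ref{thm:near} and \ref{thm:window}).

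\paragraph{Location of the phase transition.}
Let $\KK_n$ be the complete graph on $n$ vertices, with i.i.d.\ exponential edge weights $(\xi_e)$ of mean $n$. The size $|T|$ of a tree $T\subset\KK_n$ is its number of edges. For $c>0$, we define the \emph{profit} of $T$ and the size of the largest light tree by
\[
\Pi_c(T)=\sum_{e\in T}(c-\xi_e)\qquad\text{and}\qquad M_n(c)=\max\{|T| : \Pi_c(T)\geq 0\}.
\]
Seen from a vertex, $\KK_n$ looks like the infinite tree in which the edges from each vertex to its children carry the atoms $(\xi_i)_{i\geq1}$ of a Poisson process of rate $1$ on $\R_+$. On that tree, the supremum $X^c\in[0,\infty]$ of the profits of the finite subtrees containing the root is the smallest solution of Aldous' equation
\begin{equation}\label{DE}\tag{DE}
X\stackrel{(d)}{=}\sum_{i\geq1}(X_i+c-\xi_i)_+,
\end{equation}
where the $X_i$ are i.i.d.\ copies of $X$, independent of $(\xi_i)$. This is a continuous version of parking on trees \cite{ACCH,CH22,GP19}: a mass $c$ of cars arrives on each edge $e$, this edge has room for a mass $\xi_e$, and the cars which cannot park drive towards the root. We therefore call $X^c$ the \emph{flux}.

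We say that an event holds with high probability (w.h.p.) if its probability tends to $1$ as $n\to\infty$. We write $M_n\asymp u_n$ if there is a constant $A>0$ such that $u_n/A\leq M_n\leq Au_n$ w.h.p.

\begin{theorem}[Phase transition for light trees]\label{thm:PT}
The critical value is $1/4$. With $\Theta:=1-4c$, the three phases are described by the following table.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c||c|c|c|}
\hline
 & subcritical & critical & supercritical\\
 & $\Theta>0$ & $\Theta=0$ & $\Theta<0$\\
\hline\hline
$M_n(c)$ & $\asymp\ln n$ & $\asymp(\ln n)^3$ & $\asymp n$\\
\hline\hline
$c+\E[X^c]$ & $1-\sqrt{\Theta}+\ln\frac{1+\sqrt{\Theta}}{2}$ & $1-\ln 2$ & $\infty$\\
\hline
\end{tabular}
\end{center}
\end{theorem}

The last line of the table is obtained in Section \ref{sec:PT}, and the line about $M_n(c)$ in Section \ref{sec:appli}.

\paragraph{A transition of infinite order.}
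Our main result describes the emergence of the giant light tree. For $\alpha,\beta\in\R$, we set
\[
\Psi(\alpha,\beta)=\sum_{j\geq0}\frac{d_j(\alpha,\beta)}{\Gamma(j-3/2)},\qquad\text{where}\qquad \sum_{j\geq0}d_j(\alpha,\beta)z^j=\sqrt{1+\alpha z^2+\beta z^3}.
\]
The function $\Psi$ is entire and $\Psi(0,0)>0$. We then let
\begin{equation}\label{defK}
\tau=\sup\big\{t>0 : \exists\beta\in\R,\ \forall s\in[0,t],\ \Psi(s^2,\beta s^3)>0\big\}\qquad\text{and}\qquad K=\frac{\tau}{\sqrt{12}}.
\end{equation}
We shall check that $0<K<\infty$. A numerical evaluation, which is not used in the proofs, gives $\tau\approx2.8$ and $K\approx0.81$.

\begin{theorem}[Density of the giant light tree]\label{thm:near}
For every $\eta>0$ there exists $\eps_0>0$ such that for every fixed $\eps\in(0,\eps_0)$, with high probability,
\[
\exp\Big(-\frac{K+\eta}{\sqrt{\eps}}\Big)\leq\frac{M_n(1/4+\eps)}{n}\leq\exp\Big(-\frac{K-\eta}{\sqrt{\eps}}\Big).
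\]
The probability that the lower bound fails is exponentially small in $n$.
\end{theorem}

In particular the density is smaller than any power of $\eps$, which disproves the prediction of \cite{A05}. The proof has an analytic and a probabilistic part. Since the flux is infinite when $c>1/4$, we give each vertex a finite capacity $L$, in the spirit of the cutoff of Brunet and Derrida \cite{BD97}. In Section \ref{sec:near} we show that the smallest possible probability of exceeding the capacity is $\exp(-(K+o(1))/\sqrt{\eps})$. In Section \ref{sec:appli} we show that this probability is also the density of the giant tree, at the precision of the theorem. The delicate point there is to find many \emph{disjoint} profitable trees. We do so by a large deviations argument: if a small set of vertices met all of them, the rest of the graph would carry an approximate solution of \eqref{DE}, which cannot exist.

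\paragraph{Critical window.}
Our estimates allow $\eps$ to depend on $n$. The exponents turn out to be those found for paths in \cite{D13}, and we also get the exact point of the window where the size becomes polynomial.

\begin{theorem}[Critical window]\label{thm:window}
Let $\lambda\in\R$ and $c_n=1/4+\lambda/(\ln n)^2$. Then
\[
\begin{array}{ll}
\text{if }\lambda<K^2,\qquad & M_n(c_n)\asymp(\ln n)^3,\\[2mm]
\text{if }\lambda>K^2,\qquad & \dfrac{\ln M_n(c_n)}{\ln n}\xrightarrow[n\to\infty]{(\P)}1-\dfrac{K}{\sqrt{\lambda}}.
\end{array}
\]
\end{theorem}

\section{Phase transition for the flux}\label{sec:PT}

\subsection{The flux with a capacity}

For a bounded function $g\geq0$ on $(0,\infty)$, let $\CP(g)$ be the law of the sum of the atoms of a Poisson process of intensity $g(x)\dd x$. It is stochastically increasing in $g$. If the $Z_i$ are i.i.d.\ copies of $Z$, independent of $(\xi_i)$, then $\sum_i(Z_i+c-\xi_i)_+$ has law $\CP(g)$ with $g(x)=\P(Z+c>x)$.

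Fix a capacity $L\in[0,\infty]$. Let $X_0=0$, and for $t\geq0$ let $X_{t+1}\sim\CP(g_t)$ with $g_t(x)=\P(X_t\wedge L+c>x)$. The functions $g_t$ increase with $t$. Hence $X_t$ increases in law to a variable $X^{c,L}$ which solves
\begin{equation}\label{DEL}\tag{DE$_L$}
X\sim\CP(g),\qquad g(x)=\P(X\wedge L+c>x).
\end{equation}
We have $X^{c,\infty}=X^c$. Given a solution of \eqref{DEL}, we always write
\[
a=\int_0^\infty g(x)\dd x=c+\E[X\wedge L].
\]
By induction on $t$ we get the following comparison principle, where $\preceq$ is the stochastic order:
\begin{equation}\label{comp}
\text{if }\tilde X\sim\CP(\tilde g)\text{ and }\tilde g(x)\geq\P(\tilde X\wedge L+c>x)\text{ for all }x>0,\text{ then }X^{c,L}\preceq\tilde X.
\end{equation}

\begin{lemma}\label{lem:easy}
Let $c\in[1/4,1]$, $L\in[0,\infty]$ and $X=X^{c,L}$.
\begin{itemize}
\item[(i)] We have $\P(X>0)\geq1/5$, and $\P(X>y')\geq16^{-8(y'-y)-1}\,\P(X>y)$ for all reals $0\leq y\leq y'\leq L$.
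\item[(ii)] There is an absolute constant $a_{\max}$ such that if $L<\infty$ and $\P(X>L)<1/2$, then $a\leq a_{\max}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\P(X>0)=1-e^{-a}\geq1-e^{-1/4}$. For $y<L$, the function $g$ is at least $\P(X>y)$ on $(y+1/8,y+1/4)$. Asking for one atom in this interval gives $\P(X>y+1/8)\geq\P(X>y)/16$, and (i) follows by iteration.

Choose $m_0$ such that for all $m\geq m_0$, a variable of law $\CP(\frac12\mathbf 1_{(0,m)})$ exceeds $2m$ with probability at least $1/2$. If $a>m_0+1$, then $\int_{m_0}^\infty g\geq1$ and thus $\P(X>m_0)\geq1/2$. Moreover, if $m_0\leq m<L$ and $\P(X>m)\geq1/2$, then $g\geq1/2$ on $(0,m)$ and thus $\P(X>2m)\geq1/2$. Iterating, we reach $\P(X>L)\geq1/2$.
\end{proof}

\subsection{The double point and the critical value}

We shall use Landau's theorem \cite[Chapter II, Theorem 5b]{Wid}, the counterpart of Pringsheim's theorem for Laplace transforms: the abscissa of convergence of the transform of a non-negative function, when finite, is a singular point of this transform. For $\theta>0$ we set
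\[
H(\theta)=c\theta-\frac1\theta-\ln\theta,\qquad\text{so that}\qquad H'(\theta)=c-\frac14+\Big(\frac1\theta-\frac12\Big)^2.
\]

\begin{prop}[The double point]\label{prop:double}
Suppose that \eqref{DE} has an almost surely finite solution $X$. Then $c\leq1/4$ and $a=1-\sqrt{\Theta}+\ln\frac{1+\sqrt{\Theta}}{2}$. Moreover, with $\theta_1=2/(1+\sqrt{\Theta})$, the function $w(\theta)=\E[e^{\theta(X+c)}]/\theta$ satisfies $w>1$ on $(0,\theta_1)$ and $w(\theta_1)=1$.
\end{prop}

\begin{proof}
We have $a<\infty$, since otherwise there would be infinitely many atoms larger than $1$. Let $v(\theta)=\int_0^\infty e^{\theta x}g(x)\dd x$. As long as it is finite, $\E[e^{\theta X}]=e^{v(\theta)-a}$ and $\E[e^{\theta(X+c)}]=1+\theta v(\theta)$. Hence $v$ solves
\begin{equation}\label{EQ}\tag{EQ}
1+\theta v=e^{c\theta+v-a}.
\end{equation}
The implicit function theorem applies to \eqref{EQ} at $(\theta,v)=(0,a)$. By Landau's theorem, the abscissa of convergence $\theta_*$ of $v$ is therefore positive. On $(0,\theta_*)$, the function $w=v+1/\theta$ is convex, tends to $\infty$ at $0$, and \eqref{EQ} becomes
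\begin{equation}\label{curve}
w-1-\ln w=\Delta(\theta),\qquad\text{where}\quad\Delta(\theta):=a-1-H(\theta).
\end{equation}
The left-hand side is non-negative and $\Delta\to-\infty$ at infinity, so $\theta_*<\infty$. Equation \eqref{curve} also shows that $w(\theta_*)<\infty$. If we had $w(\theta_*)\neq1$, the implicit function theorem would continue $v$ across $\theta_*$. Thus there is a first point $\theta_1\leq\theta_*$ at which $w=1$.

Since $w$ is convex and larger than $1$ on $(0,\theta_1)$, its derivative has a finite limit at $\theta_1^-$. Differentiating \eqref{curve} gives $(1-1/w)w'=\Delta'$, so that
\[
\Delta(\theta_1)=\Delta'(\theta_1)=0.
\]
In other words $(\theta_1,1)$ is a double point of the curve \eqref{curve}. The equation $H'(\theta_1)=0$ imposes $c\leq1/4$ and $1/\theta_1=(1\pm\sqrt\Theta)/2$. The function $\Delta$ increases between these two roots and is positive on $(0,\theta_1)$, so $\theta_1$ is the smaller one. Finally $a=1+H(\theta_1)$ is the announced value.
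\end{proof}

\begin{prop}[Exponential moment of the flux]\label{prop:exist}
If $c\leq1/4$, then $\E[e^{2(X^c+c)}]\leq2$.
\end{prop}

\begin{proof}
We take $L=\infty$ and set $a_t=c+\E[X_t]$ and $w_t(\theta)=\E[e^{\theta(X_t+c)}]/\theta$ for $\theta>0$. The $j$th cumulant of $X_{t+1}$ is $\E[(X_t+c)^{j+1}]/(j+1)$, so $a_t$ is a polynomial in $c$. The computation leading to \eqref{EQ} gives $w_{t+1}=\exp(w_t-a_t+H)$. Hence $w_t(2)$ is a finite and continuous function of $c\geq0$, equal to $1/2$ at $c=0$. With $g_{-1}=0$, we also have
\[
w_t-\ln w_t-a_t+H=\ln\frac{\E[e^{\theta X_{t+1}}]}{\E[e^{\theta X_t}]}=\int_0^\infty(e^{\theta x}-1)\big(g_t(x)-g_{t-1}(x)\big)\dd x,
\]
and the right-hand side is non-decreasing in $\theta$. Taking the derivative at $\theta=2$, we obtain
\[
\Big(1-\frac1{w_t(2)}\Big)w_t'(2)\geq\frac14-c.
\]
Thus $w_t(2)\neq1$ for all $c<1/4$. By continuity, $w_t(2)\leq1$ for all $c\leq1/4$, and it remains to let $t\to\infty$.
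\end{proof}

These two propositions give the last line of the table of Theorem \ref{thm:PT}.

\section{The near-critical flux}\label{sec:near}

The goal of this section is the following estimate.

\begin{prop}[Optimal overflow]\label{prop:overflow}
Let $\eta>0$. If $\eps>0$ is small enough and $c=1/4+\eps$, then
\begin{itemize}
\item[(i)] there exists $L\leq K/\sqrt\eps$ such that $\E[(X^{c,L}-L)_+]\leq\exp(-(K-\eta)/\sqrt\eps)$,
\item[(ii)] for every $L\in[0,\infty)$ we have $\P(X^{c,L}>L)\geq\exp(-(K+\eta)/\sqrt\eps)$.
\end{itemize}
\end{prop}

\subsection{Deformations of the cusp}

We first observe that below the capacity, a solution of \eqref{DEL} is determined by the single number $a$. For any $c\in(0,1]$ and $a>0$, define two real functions $g_{c,a}$ and $G_{c,a}$ on $[0,\infty)$ by
\begin{equation}\label{volterra}
g_{c,a}=1\text{ on }[0,c),\qquad g_{c,a}(y+c)=G_{c,a}(y)=1-e^{-a}\Big(1+\sum_{j\geq1}\frac1{j!}\int_0^y g_{c,a}^{*j}(x)\dd x\Big)\quad\text{for }y\geq0.
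\end{equation}
This is a recursive definition over intervals of length $c$, and it shows that $G_{c,a}(y)$ is continuous in $(c,a,y)$. If $X$ solves \eqref{DEL} and $a=c+\E[X\wedge L]<\infty$, the same recursion gives
\begin{equation}\label{tail}
\P(X>y)=G_{c,a}(y)\qquad\text{for }0\leq y\leq L.
\end{equation}
In general $G_{c,a}$ changes sign, and we want to know where. We parametrize the neighborhood of the critical point by
\[
c=\frac14+\eps,\qquad a=1-\ln2+2\eps+b,
\]
so that the function $\Delta$ of \eqref{curve} satisfies
\begin{equation}\label{cubic}
\Delta(2-u)=b+\eps u+\int_0^u\Big(\frac1{2-x}-\frac12\Big)^2\dd x=b+\eps u+\frac{u^3}{48}+O(u^4).
\end{equation}
When $\eps=b=0$, the double point is thus a cusp.

\begin{lemma}\label{lem:asymp}
\begin{itemize}
\item[(i)] For every $\theta\in(0,2)$ there is $C_\theta$ such that for $(\eps,b)$ small enough, we have $|G_{c,a}(y)|\leq C_\theta e^{-\theta y}$ for all $y\geq0$, and $\int_0^\infty g_{c,a}=a$.
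\item[(ii)] If $y\to\infty$, $48\eps y^2\to\alpha$ and $48by^3\to\beta$ with $\alpha,\beta\in\R$, then
\[
y^{5/2}e^{2y}\,G_{c,a}(y)\longrightarrow\frac{\Psi(\alpha,\beta)}{\sqrt{24e}}.
\]
\end{itemize}
\end{lemma}

In particular the tail of the critical flux displays the exponent $5/2$ of critical fully parked trees \cite{CC25}.

\begin{proof}
We drop the indices $c,a$. Let $N(y)=\int_0^y|g(x)|e^{-4x}\dd x$. By \eqref{volterra} we have $N(y+c)\leq(1+e^{N(y)})/4$, so $N\leq1$ by induction. Hence for $\Re\theta\leq-4$, the transform $v(\theta)=\int_0^\infty e^{\theta x}g(x)\dd x$ converges and $|v|\leq1$. Taking transforms in \eqref{volterra}, we see that $v$ solves \eqref{EQ} and that, with $w=v+1/\theta$,
\[
W(\theta):=\int_0^\infty e^{\theta y}G(y)\dd y=\frac{e^{v-a}-1}{\theta}=e^{-c\theta}w-\frac1\theta.
\]
Let $v_0$ and $w_0$ correspond to $\eps=b=0$. By \eqref{tail} and Propositions \ref{prop:double} and \ref{prop:exist}, the function $v_0$ is analytic for $\Re\theta<2$ and continuous for $\Re\theta\leq2$. On this closed half-plane, it solves \eqref{EQ} and $|1+\theta v_0|\leq2$. We now continue $v$ analytically for small $(\eps,b)$, in three regions.

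\emph{Near infinity.} If $R\geq4$ is a large constant, $|\theta|\geq R$ and $\Re\theta\leq3$, then $v\mapsto(e^{c\theta+v-a}-1)/\theta$ is a contraction of the closed unit disk. Its fixed point is analytic in $\theta$ and is $O(1/|\theta|)$. It agrees with our transform for $\Re\theta\leq-R$, and with $v_0$ when $\eps=b=0$. In this region $W-(e^{-a}-1)/\theta=O(|\theta|^{-2})$. By Cauchy's estimates, $W'''=O(|\theta|^{-2})$ for $|\theta|\geq2R$ and $\Re\theta\leq2$.

\emph{Near the cusp.} Let $\Omega(\zeta)=1+\zeta+O(\zeta^2)$ be the analytic function such that $\Omega-1-\ln\Omega=\zeta^2/2$ near $0$. Write $\theta=2-u$ and $s=|\eps|^{1/2}+|b|^{1/3}$. By \eqref{cubic}, if $r_0$ is a small constant, then $|48\Delta/u^3-1|\leq1/2$ on
\[
\mathcal U=\{u : 20s<|u|<2r_0,\ |\arg u|<2\pi/3\}.
\]
Using principal branches, we get an analytic solution of \eqref{EQ} on $\mathcal U$ by setting
\begin{equation}\label{local}
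w=\Omega\Big(\frac{u^{3/2}}{\sqrt{24}}\sqrt{48\Delta/u^3}\Big).
\end{equation}
When $\eps=b=0$ it agrees with $w_0$, because $w_0>1$ on $(0,2)$.

\emph{In between.} On the compact set $\{\Re\theta\leq2,\ |\theta|\leq2R,\ |\theta-2|\geq r_0\}$, we claim that the implicit function theorem applies to \eqref{EQ} at every point $(\theta,v_0(\theta))$. The relevant derivative is $-1$ at $\theta=0$ and $\theta(1-w_0)$ elsewhere. If $\Re\theta=2$ and $\theta\neq2$, then $|w_0|\leq2/|\theta|<1$. If $\Re\theta<2$ and $w_0(\theta)=1$, then differentiating \eqref{EQ} gives $v_0=\theta/4$. This reads $1-1/\theta=\theta/4$, that is $\theta=2$, a contradiction. By compactness, for small $(\eps,b)$ there is a uniformly bounded analytic solution on a fixed neighborhood of this set, which tends to $v_0$ as $(\eps,b)\to0$.

By local uniqueness, the three solutions agree on the overlaps of the regions inside $\{\Re\theta\leq2\}$. So $v$ is analytic on $\{\Re\theta<2-20s\}$. Equation \eqref{EQ} gives $v(0)=a$, hence $W$ is analytic there too. By Laplace inversion and a shift of the contour, for every $\sigma<2-20s$ and $y>0$,
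\begin{equation}\label{inversion}
y^3G(y)=\frac1{2\pi i}\int_{\Re\theta=\sigma}W'''(\theta)e^{-\theta y}\dd\theta.
\end{equation}
Taking $\sigma<2$ fixed, we get the bound of (i) for $y\geq1$, and it holds for $y\leq1$ by continuity. It follows that $\int_0^\infty g=v(0)=a$.

In the regime of (ii), the product $sy$ is bounded. We take $\sigma=2-\rho/y$, where $\rho$ is a large constant with $\rho>40sy$. The part $|u|\geq r_0$ of the line contributes $O(e^{-2y})$ to \eqref{inversion}. On the remaining part, we write $W=(e^{-c\theta}-1/\theta)+B(u)$ with $B=e^{-c\theta}(w-1)$, and the first term again contributes $O(e^{-2y})$. By \eqref{local} we have $B=O(|u|^{3/2})$ on $\mathcal U$, so that $B'''=O(|u|^{-3/2})$ on our contour. Moreover, by \eqref{cubic},
\[
y^{3/2}B(x/y)\longrightarrow\frac{\sqrt{x^3+\alpha x+\beta}}{\sqrt{24e}}=\frac1{\sqrt{24e}}\sum_{j\geq0}d_j(\alpha,\beta)x^{3/2-j}
\]
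locally uniformly in a neighborhood of the line $\Re x=\rho$. By dominated convergence,
\[
y^{5/2}e^{2y}G(y)\longrightarrow\frac1{\sqrt{24e}}\sum_{j\geq0}\frac{d_j(\alpha,\beta)}{2\pi i}\int_{\Re x=\rho}-\big(x^{3/2-j}\big)'''e^x\dd x=\frac1{\sqrt{24e}}\sum_{j\geq0}\frac{d_j(\alpha,\beta)}{\Gamma(j-3/2)}.\qedhere
\]
\end{proof}

\subsection{The limiting profile}

\begin{lemma}\label{lem:profile}
Let $\alpha\geq0$, $\beta\in\R$ and $f(t)=t^{-5/2}\Psi(\alpha t^2,\beta t^3)$ for $t>0$.
\begin{itemize}
\item[(i)] If $(\alpha,\beta)\neq(0,0)$, then $f$ takes negative values.
\item[(ii)] If $f\geq0$ on $(0,1]$, then $f>0$ on $(0,1)$.
\end{itemize}
Moreover $0<\tau<\infty$.
\end{lemma}

\begin{proof}
Let $P(x)=x^3+\alpha x+\beta$. We have $f(t)=\sum_jd_j(\alpha,\beta)t^{j-5/2}/\Gamma(j-3/2)$, so that for large $x$,
\[
\int_0^\infty t^2f(t)e^{-xt}\dd t=\big(\sqrt{P}\big)''(x).
\]
In the case (i), the polynomial $P$ has a single real root $x_0$, which is simple. If $f$ were non-negative, the identity would extend to all $x>x_0$ by Landau's theorem. This is impossible since the right-hand side tends to $-\infty$ as $x\downarrow x_0$.

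For (ii), we view $f$ as a distribution supported by $[0,\infty)$, by taking the Hadamard finite part of its only non-integrable term $t^{-5/2}/\Gamma(-3/2)$. Its Laplace transform is then $\sqrt P$. Hence $f*f$ has transform $P$ and vanishes on $(0,\infty)$. Suppose that $f(t_0)=0$ with $t_0\in(0,1)$. Since $f\geq0$ around $t_0$, we have $f(t_0-t)=O(t^2)$. Against a function which vanishes to second order at $0$, the finite part is an ordinary integral. We get $0=f*f(t_0)=\int_0^{t_0}f(t)f(t_0-t)\dd t$. But this integral is positive because the zeros of $f$ are isolated.

Finally $\tau>0$ since $\Psi(0,0)>0$. If $\tau=\infty$, there are $\beta_j$ such that $\Psi(s^2,\beta_js^3)>0$ on $[0,j]$. With $s_j=1+|\beta_j|^{1/3}$, any limit point $(\alpha,\beta)$ of $(s_j^{-2},\beta_js_j^{-3})$ contradicts (i).
\end{proof}

\subsection{The overflow}

\begin{proof}[Proof of Proposition \ref{prop:overflow}, upper bound]
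Fix $0<t<t'<\tau$ and $\beta$ such that $\Psi(s^2,\beta s^3)>0$ on $[0,t']$. We set
\[
L=\frac{t}{\sqrt{48\eps}},\qquad L'=\frac{t'}{\sqrt{48\eps}},\qquad b=\frac{\beta(48\eps)^{3/2}}{48},
\]
and write $g=g_{c,a}$ and $G=G_{c,a}$ for the corresponding value of $a$.

For small $\eps$ we have $G>0$ on $[0,L']$. Indeed, suppose that $G(y_\eps)\leq0$ with $y_\eps\leq L'$, along a sequence $\eps\to0$. A subsequence with $y_\eps\to\infty$ is excluded by Lemma \ref{lem:asymp}(ii). A subsequence with $y_\eps\to y<\infty$ would give $\P(X^{1/4}>y)=0$, which is excluded by Lemma \ref{lem:easy}(i).

Next, choose $\theta<2$ with $\theta t'>2t$. By Lemma \ref{lem:asymp}, the integral $\int_L^{L+1}G$ is of order $L^{-5/2}e^{-2L}$, whereas $\int_{L'}^\infty|G|=O(e^{-\theta L'})$. Therefore $\int_L^\infty G>0$ for small $\eps$. The function $\tilde g=g\mathbf 1_{(0,L+c)}$ is thus non-negative, with total mass $\tilde a=a-\int_L^\infty G<a$. If $\tilde X\sim\CP(\tilde g)$, then by \eqref{volterra},
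\[
\P(\tilde X\leq y)=e^{a-\tilde a}(1-G(y))\geq1-G(y)\qquad\text{for }0\leq y<L.
\]
This means that $\P(\tilde X\wedge L+c>x)\leq\tilde g(x)$ for all $x>0$, so $X^{c,L}\preceq\tilde X$ by \eqref{comp}. By Lemma \ref{lem:asymp}(i), for each $\theta\in(0,2)$ the quantity $\E[e^{\theta\tilde X}]$ stays bounded as $\eps\to0$. Hence $\E[(X^{c,L}-L)_+]=O(e^{-\theta L})$. We conclude by taking $\theta$ close to $2$ and $t$ close to $\tau$, since $2\tau/\sqrt{48}=K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:overflow}, lower bound]
Suppose that the bound fails along a sequence $\eps\to0$, for capacities $L=L(\eps)$. We write $X=X^{c,L}$, let $g$, $a$ and $b$ be the associated quantities, and extract subsequences freely. Since $\P(X>L)\to0$, Lemma \ref{lem:easy} shows that $L\to\infty$ and that $a\leq a_{\max}$.

We first prove that $b\to0$. For $0<m<L$ we have
\[
1-\exp\Big(-\int_m^\infty g\Big)\leq\P(X>m)=\P(X\wedge L>m)\leq\frac{a_{\max}}{m}.
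\]
We can thus assume that $X$ converges in law to a finite variable $X'$, and that $g$ converges in $L^1$ to $\P(X'+1/4>\cdot)$. Then $X'$ solves \eqref{DE} at the critical point, and Proposition \ref{prop:double} gives $a\to1-\ln2$.

Let $s=\eps^{1/2}+|b|^{1/3}$, which tends to $0$. Suppose that $sL\to\infty$, and let $(\alpha,\beta)\neq(0,0)$ be a limit point of $(48\eps/s^2,48b/s^3)$. By \eqref{tail} and Lemma \ref{lem:asymp}(ii) with $y=t/s$, we get $\Psi(\alpha t^2,\beta t^3)\geq0$ for all $t>0$, against Lemma \ref{lem:profile}(i).

So $sL$ is bounded, and we can assume that $(48\eps L^2,48bL^3)\to(\alpha,\beta)$. Taking now $y=tL$, we get $\Psi(\alpha t^2,\beta t^3)\geq0$ for $t\leq1$. By Lemma \ref{lem:profile}(ii) the inequality is strict for $t<1$. This has two consequences. First, $\sqrt\alpha\leq\tau$ by \eqref{defK}, so that $2L\leq(K+o(1))/\sqrt\eps$. Second, $\P(X>tL)=e^{-2tL+o(L)}$ for each $t\in(0,1)$. Using Lemma \ref{lem:easy}(i) and letting $t\to1$, we obtain
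\[
\P(X>L)\geq e^{-(2+o(1))L}\geq\exp\Big(-\frac{K+o(1)}{\sqrt\eps}\Big),
\]
which is a contradiction.
\end{proof}

\section{Application to the size of light trees}\label{sec:appli}

\subsection{Upper bounds}

Fix $c$ and $L\in[0,\infty]$. On a rooted tree $T$ with weighted edges, define the flux recursively from the leaves by
\[
\vphi_T(x)=\sum_{x'\text{ child of }x}\big(\vphi_T(x')\wedge L+c-\xi_{xx'}\big)_+.
\]
If $o$ is the root, an induction on the height gives
\begin{equation}\label{profit}
\Pi_c(T)\leq\vphi_T(o)\wedge L+\sum_{x\in T}(\vphi_T(x)-L)_+.
\end{equation}
For a vertex $x$ of $\KK_n$, let $F_x$ be the maximum of $\vphi_T(x)$ over the trees $T\subset\KK_n$ rooted at $x$. Note that $\vphi_T(x)\leq F_x$ for every rooted tree $T\subset\KK_n$ and every $x\in T$.

\begin{lemma}\label{lem:dom}
We have $F_x\preceq X^{c,L}$.
\end{lemma}

\begin{proof}
We use the edge-splitting argument of van den Berg and Kesten \cite{BK85}. Let $\mathbb T$ be the tree of self-avoiding paths issued from $x$. Each edge of $\mathbb T$ is a copy of an edge of $\KK_n$ and inherits its weight. Each tree of $\KK_n$ rooted at $x$ lifts to a subtree of $\mathbb T$ which contains at most one copy of any edge. Consider the event that some lifted tree has flux larger than $y$ at the root.

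We now give independent weights $\xi_e^{(j)}$ to the copies of $e$, for one edge $e$ after the other. Given all the other weights, our event is either certain or of the form $\bigcup_j\{\xi_e^{(j)}\in I_j\}$, where the $I_j$ are initial segments of $\R_+$. When the copies share the same weight, its probability is $\max_j\P(\xi_e\in I_j)$, so it can only increase when they become independent.

At the end, each vertex of $\mathbb T$ has at most $n$ children, with independent exponential weights of mean $n$. These can be realized as some of the atoms of a Poisson process of rate $1$. By induction on the height, the flux at the root of $\mathbb T$ is dominated by $X^{c,L}$, and it bounds the flux of every lifted tree.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:PT}, \ref{thm:near} and \ref{thm:window}]
In each case we bound $M_n(c)$ by using the flux at a larger parameter $c_1$. The point is that $\Pi_c(T)\geq0$ implies $\Pi_{c_1}(T)\geq(c_1-c)|T|$.

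\emph{Subcritical case.} We take $c_1=1/4$ and $L=\infty$. By Lemma \ref{lem:dom} and Proposition \ref{prop:exist}, we have $\P(\max_xF_x>\ln n)\leq2/n$. By \eqref{profit}, w.h.p.\ $M_n(c)\leq4\ln n/\Theta$.

\emph{Critical window.} Let $\lambda_1>\max(\lambda,0)$ and $c_1=1/4+\lambda_1/(\ln n)^2$. Given $\eta>0$, let $L=O(\ln n)$ be the capacity of Proposition \ref{prop:overflow}(i) for $c_1$. Then
\[
\frac{\lambda_1-\lambda}{(\ln n)^2}\,M_n(c_n)\leq L+\sum_x(F_x-L)_+,\qquad\text{and}\qquad\E\Big[\sum_x(F_x-L)_+\Big]\leq n^{1-(K-\eta)/\sqrt{\lambda_1}}.
\]
If $\lambda<K^2$, we can choose $\lambda_1$ and $\eta$ so that this expectation tends to $0$, and $M_n(c_n)=O((\ln n)^3)$ w.h.p. This includes the critical case of Theorem \ref{thm:PT}. If $\lambda>K^2$, we apply Markov's inequality and let $\lambda_1\downarrow\lambda$ and $\eta\downarrow0$.

\emph{Near-critical case.} Let $c=1/4+\eps$ and $c_1=c+\eps^2$, with $\eps$ small and fixed. By Proposition \ref{prop:overflow}(i), there is $L<\infty$ such that $\E[(X^{c_1,L}-L)_+]\leq\mu:=\exp(-(K-\eta/2)/\sqrt\eps)$. Fix an integer $k\geq2(L+1)/\eps^2$, and define $F_x^{(k)}\leq F_x$ as $F_x$ but using only trees of height at most $k$. Let $T$ be a rooted tree with $\Pi_c(T)\geq0$. By deleting the edges whose depth lies in a suitable class modulo $k$, we remove at most $|T|/k$ edges and leave components of height at most $k$. Applying \eqref{profit} to each of them gives
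\[
\eps^2|T|\leq\Pi_{c_1}(T)\leq L+\frac{(L+1)|T|}{k}+\sum_x(F^{(k)}_x-L)_+.
\]
The variable $F_x^{(k)}$ only depends on the weighted ball of radius $k$ around $x$ in the sparse Erd\H{o}s--R\'enyi graph of the edges of weight at most $L+1$. The balls around two given vertices are asymptotically independent, and all the moments of $F^{(k)}_x$ are bounded by Lemma \ref{lem:dom}. Hence the last sum has variance $o(n^2)$ and is at most $2\mu n$ w.h.p. We get $M_n(c)\leq2(L+2\mu n)/\eps^2$, which gives the claim for small $\eps$.
\end{proof}

\subsection{Supercritical case: the giant tree}

The distance between two sets of vertices is the smallest weight of a path joining them. The next lemma relies on the usual exploration of first passage percolation, as in \cite{J99}.

\begin{lemma}\label{lem:dist}
Let $1\leq m\leq n/2$ be an integer. With probability at least $1-e^{-m}$, any two sets of at least $m$ vertices of $\KK_n$ are within distance $24\ln(en/m)$.
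\end{lemma}

\begin{proof}
Fix a set of $m$ vertices, and let $R$ be the radius at which the ball around it first contains more than $n/2$ vertices. Then $R$ is a sum of independent exponential variables with rates $j(n-j)/n\geq j/2$, for $m\leq j\leq n/2$. Thus $\E[e^{mR/4}]\leq\exp(\sum_jm/j)\leq(en/m)^m$, and $\P(R>12\ln(en/m))\leq(en/m)^{-2m}$. There are at most $(en/m)^m$ such sets, and two balls with more than $n/2$ vertices intersect.
\end{proof}

Let $q(c)=\inf_{0\leq L<\infty}\P(X^{c,L}>L)$. The following result converts a lower bound on $q$ into a giant tree. The powers of $\Lambda$ are not optimized.

\begin{prop}[Large deviations for the giant tree]\label{prop:giant}
There is an absolute constant $\Lambda_0$ with the following property. Let $c_0\in(0,1/2]$, let $\Lambda\geq\Lambda_0$ be an integer, and suppose that $e^{-\sqrt\Lambda}\leq q\leq q(c_0)$ and $nq\geq\Lambda^{20}$. Then
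\[
\P\big(M_n(c_0+2/\Lambda)<nq\Lambda^{-12}\big)\leq\exp(-nq\Lambda^{-12}).
\]
\end{prop}

\begin{proof}
We set $c=c_0+1/\Lambda$, $c'=c_0+2/\Lambda$ and
\[
h=\frac1{2\Lambda},\quad\gamma=\frac1{8\Lambda},\quad p=\frac{\gamma q}{10},\quad k=\Lambda^2,\quad D=\Lambda^5,\quad J=\Lambda^7,\quad r=\lceil nq\Lambda^{-11}\rceil.
\]
The \emph{grid} is the set of the $2\Lambda^2+1$ multiples of $h$ in $[0,\Lambda]$. For a set of vertices $V$ and $x\in V$, let $Y(x,V)\geq0$ be the maximum of $\Pi_c(T)$ over the trees $T\ni x$ with vertices in $V$. We write
\[
N_V(y)=\frac1n\#\{x\in V : Y(x,V)>y\},\qquad y\in\R.
\]
We say that $V$ is \emph{poor} if it contains no tree with $\Pi_{c'}(T)>\Lambda$. Subsets of a poor set are poor. In a poor set we have $Y\leq\Lambda$, and any tree with $\Pi_c(T)\geq0$ has at most $k$ edges. Our main task is to prove that no set of at least $n-r$ vertices is poor.

We split the vertices into $J$ deterministic blocks, of sizes between $n/(2J)$ and $2n/J$. For $0\leq t\leq D$, let $\cV_t$ be the family of sets obtained from the whole vertex set by removing at most $t$ blocks and at most $r+tk$ other vertices. The removed blocks contain at most $\gamma n$ vertices, and $r+tk\leq2r\leq pn$.

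\medskip\noindent\emph{Step 1: adding one vertex.}
Fix a set $V$, condition on the weights inside $V$, and assume that $V$ is poor. Let $\underline N(y)=\min_{|S|\leq k}N_{V\setminus S}(y)$, and let $\Phi_V(y)$ be the probability that a variable of law $\CP(\underline N(\cdot-c))$ exceeds $y$. For $x\notin V$, let $E(x,V,y)$ be the event that $V\cup\{x\}$ is not poor or that $Y(x,V\cup\{x\})>y$. We claim that its conditional probability is at least $\Phi_V(y)$.

To see this, attach to the atoms $\xi_1<\xi_2<\cdots$ of a Poisson process of rate $1$ independent uniform vertices $x_1,x_2,\ldots$ of $\KK_n$. We realize the weight of the edge from $x$ to a vertex of $V$ as the first atom carrying this vertex. We then grow a tree from $\{x\}$. At step $i$, let $S$ be the set of vertices of $V$ already used. Set $Z_i=Y(x_i,V\setminus S)$ if $x_i\in V\setminus S$, and $Z_i=-\infty$ otherwise. If $Z_i+c-\xi_i>0$, we add the edge $xx_i$ and a tree achieving $Y(x_i,V\setminus S)$. This increases the profit by at least $Z_i+c-\xi_i$.

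If the tree ever has more than $k$ edges, then $V\cup\{x\}$ is not poor. In this case we stop and set the later $Z_i$ to $+\infty$. Until then $|S|\leq k$. So given the atoms and $x_1,\ldots,x_{i-1}$, the tail function of $Z_i$ is always at least $\underline N$. We can therefore couple the $Z_i$ with smaller i.i.d.\ variables $Z_i'\in[-\infty,\infty)$ of tail function $\underline N$, independent of the atoms. The event $E(x,V,y)$ contains $\{\sum_i(Z_i'+c-\xi_i)_+>y\}$, which proves the claim.

\medskip\noindent\emph{Step 2: adding one block.}
Let $U$ be a block disjoint from $V$. Given the weights inside $V$, the events $E(x,V,y)$ for $x\in U$ are independent. Recall that a binomial variable of mean $\mu$ is below $\mu-d$ with probability at most $e^{-d^2/(2\mu)}$. We take $\mu=\Phi_V(y)|U|$ and $d=\gamma\mu+p|U|$, so that $d^2\geq4\gamma\mu p|U|$. If $V$ is poor, the inequality
\begin{equation}\label{block}
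\#\{x\in U : E(x,V,y)\text{ holds}\}\geq\big((1-\gamma)\Phi_V(y)-p\big)|U|
\end{equation}
thus fails with conditional probability at most $e^{-2\gamma p|U|}\leq\exp(-nq\Lambda^{-9}/640)$. The number of triples $(V,U,y)$ with $V\in\cV_D$ and $y$ in the grid is at most
\[
2^J\Big(\frac{en}{2r}\Big)^{2r}J(2\Lambda^2+1)\leq\exp(6nq\Lambda^{-10}).
\]
Hence with probability at least $1-\exp(-nq\Lambda^{-10})$, the bound \eqref{block} holds for all such triples with $V$ poor and $U$ disjoint from $V$. We work on this event from now on.

\medskip\noindent\emph{Step 3: an approximate fixed point.}
Suppose that $\cV_0$ contains a poor set. We can then define, for $0\leq t\leq D$,
\[
G_t(y)=\min\{N_V(y) : V\in\cV_t\text{ poor}\}.
\]
This is non-increasing in $t$ and in $y$. Moreover $G_t(\Lambda)=0$, and $G_t(y)\geq1-\gamma-p$ for $y<0$. Let $\Phi_t$ be the tail function of $\CP(G_t(\cdot-c))$.

Let $t<D$, let $V\in\cV_t$ be poor, and let $U$ be one of the blocks which were not removed to form $V$. For $|S|\leq k$, the set $(V\setminus U)\setminus S$ is poor and belongs to $\cV_{t+1}$. Hence $\Phi_{V\setminus U}\geq\Phi_{t+1}$. Since $V$ is poor, for $x\in U\cap V$ the event $E(x,V\setminus U,y)$ implies $Y(x,V)>y$. We apply \eqref{block} to $V\setminus U$, sum over these blocks, and discard the at most $pn$ other removed vertices. This gives, on the grid,
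\[
G_t\geq(1-\gamma)^2\Phi_{t+1}-2p.
\]
Now the sum of $\ln(G_t(y)+p)$ over the grid decreases by at most $(2\Lambda^2+1)\ln(2/p)\leq\gamma D$ between $t=0$ and $t=D$. So there is $t<D$ such that no term decreases by more than $\gamma$ from $t$ to $t+1$. For this $t$, we have $G_{t+1}\geq(1-\gamma)G_t-p$ on the grid. With $G=G_{t+1}$ and $\Phi=\Phi_{t+1}$, we obtain $G\geq(1-\gamma)^3\Phi-3p$ on the grid. In particular $\Phi(\Lambda)\leq q/2$. By monotonicity and the bound for $y<0$, we also get
\begin{equation}\label{approx}
G(y)\geq(1-\gamma)^3\Phi(y+h)-3p\qquad\text{for all }y\leq\Lambda.
\end{equation}

Let $X\sim\CP(G(\cdot-c))$, whose tail function is $\Phi$. Let $L=\min\{y\geq0 : \Phi(y)\leq q/2\}\leq\Lambda$ and $\kappa=(1-\gamma)^4$. If $y+h<L$, then $3p\leq\gamma(1-\gamma)^3\Phi(y+h)$, and \eqref{approx} yields $G(y)\geq\kappa\Phi(y+h)$. In other words,
\[
G(z-c)\geq\kappa\,\P(X\wedge L+c-h>z)\qquad\text{for all }z>0.
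\]
The variable $\kappa X$ has law $\CP(\tilde g)$ with $\tilde g(z)=\kappa^{-1}G(z/\kappa-c)$. Since $\kappa(c-h)\geq c-h-4\gamma=c_0$, we have $\tilde g(z)\geq\P((\kappa X)\wedge(\kappa L)+c_0>z)$. The comparison principle \eqref{comp} gives $X^{c_0,\kappa L}\preceq\kappa X$. Hence
\[
q(c_0)\leq\P(X>L)\leq q/2,
\]
which contradicts our assumption. So no set of $\cV_0$ is poor.

\medskip\noindent\emph{Step 4: gluing.}
Take a maximal family of vertex-disjoint trees with $\Pi_{c'}>\Lambda$. The uncovered vertices form a poor set, so the family covers more than $r$ vertices. Link two trees of the family when they are within distance $\Lambda$. Let $m=\lceil r/3\rceil$, so that $24\ln(en/m)\leq\Lambda$. On the event of Lemma \ref{lem:dist}, some cluster of linked trees covers at least $r/3$ vertices. Indeed, otherwise we could split the clusters into two groups covering at least $m$ vertices each.

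If this cluster has $j$ trees, we connect them by $j-1$ paths of weight at most $\Lambda$. The resulting graph has a spanning tree $T$ which contains the $j$ trees. Then $\Pi_{c'}(T)\geq j\Lambda-(j-1)\Lambda>0$ and $|T|\geq r/3-1\geq nq\Lambda^{-12}$. The total probability of failure is at most $\exp(-nq\Lambda^{-10})+e^{-m}\leq\exp(-nq\Lambda^{-12})$.
\end{proof}

\begin{proof}[Proof of the lower bounds, supercritical case]
Let $\eta>0$. For small $\eps$, we take
\[
\Lambda=\lceil\eps^{-2}\rceil,\qquad c_0=\frac14+\eps-\frac2\Lambda,\qquad q=\exp\Big(-\frac{K+\eta/2}{\sqrt\eps}\Big).
\]
Then $e^{-\sqrt\Lambda}\leq q\leq q(c_0)$ by Proposition \ref{prop:overflow}(ii), and $q\Lambda^{-12}\geq\exp(-(K+\eta)/\sqrt\eps)$. When $\eps$ is fixed, the condition $nq\geq\Lambda^{20}$ holds for large $n$, and Proposition \ref{prop:giant} completes the proof of Theorem \ref{thm:near}. The supercritical case of Theorem \ref{thm:PT} follows since $M_n$ is non-decreasing in $c$. When $\eps=\lambda/(\ln n)^2$ with $\sqrt\lambda>K+\eta$, the condition also holds for large $n$. We get $M_n(c_n)\geq n^{1-(K+\eta)/\sqrt\lambda}$ w.h.p., which completes the case $\lambda>K^2$ of Theorem \ref{thm:window}.
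\end{proof}

\subsection{Subcritical and critical cases}

It remains to build light trees of size $\ln n$ and $(\ln n)^3$. For the latter, we use the profit of a short and very light path to pay for a piece of a slightly supercritical tree.

\begin{proof}[Proof of the remaining lower bounds in Theorems \ref{thm:PT} and \ref{thm:window}]
Fix $c_*>0$. To \emph{examine} a vertex is to reveal the weights of its edges to all unexamined vertices. If the lightest of them is at most $c_*$, we move along this edge and examine its other end. Otherwise we start a new attempt from an unexamined vertex. As long as more than $n/2$ vertices are unexamined, each step succeeds with conditional probability at least $\pi_0=1-e^{-c_*/2}$. Let $j=\lfloor\ln n/(4\ln(1/\pi_0))\rfloor$. We stop after $j$ consecutive successes, without examining the last vertex $o$. Each attempt achieves this with probability at least $n^{-1/4}$. So w.h.p.\ we stop after examining at most $n^{2/3}$ vertices, and we have found a path of $j$ edges of weight at most $c_*$. Taking $c_*=c$ settles the subcritical case.

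Now let $c_n=1/4+\lambda/(\ln n)^2$ with $\lambda\in\R$, and take $c_*=1/8$. For large $n$ our path has profit $\Pi_{c_n}\geq\delta\ln n$, for an absolute constant $\delta>0$. Given the exploration, the set $V\ni o$ of unexamined vertices carries i.i.d.\ exponential weights of mean $n$. It is a copy of $\KK_{|V|}$ with weights multiplied by $n/|V|=1+O(n^{-1/3})$.

Fix $A>3K$ such that $73K/A\leq\delta/2$, and let
\[
k=\Big\lfloor\frac{\delta(\ln n)^3}{6(3A^2+|\lambda|)}\Big\rfloor.
\]
We say that a tree in $V$ is \emph{good} if it has between $k$ and $3k$ edges and average weight at most $1/4+3A^2/(\ln n)^2$. A good tree satisfies $\Pi_{c_n}\geq-\frac\delta2\ln n$.

By the second case of Theorem \ref{thm:window}, w.h.p.\ $V$ contains a tree with at least $n^{1-2K/A}$ edges and average weight at most $1/4+2A^2/(\ln n)^2$. We partition its edges into subtrees of sizes between $k$ and $3k$. To do so, we root it, and as long as more than $3k$ edges remain, we take a deepest vertex with at least $k$ descendants and detach some of its branches, of total size between $k$ and $2k$. Since weights are non-negative, a proportion at least $A^2/(\ln n)^2$ of the edges lie in good pieces. Hence w.h.p.\ good trees cover at least $m=\lceil n^{1-3K/A}\rceil$ vertices.

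By Lemma \ref{lem:dist}, w.h.p.\ all but at most $m=o(n)$ vertices of $V$ are then within distance $73(K/A)\ln n\leq\frac\delta2\ln n$ of a good tree, the distance being measured inside $V$. By symmetry, w.h.p.\ the vertex $o$ is one of them. The union of our path, of a good tree closest to $o$ and of a shortest path in $V$ between them is a tree. It has at least $k$ edges and its profit is at least $(\delta-\frac\delta2-\frac\delta2)\ln n=0$. This completes the proof of Theorem \ref{thm:window}, and that of Theorem \ref{thm:PT} by taking $\lambda=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A98} D.~Aldous. On the critical value for `percolation' of minimum-weight trees in the mean-field distance model. \emph{Combin. Probab. Comput.} 7 (1998).

\bibitem{A05} D.~Aldous. Percolation-like scaling exponents for minimal paths and trees in the stochastic mean field model. \emph{Proc. R. Soc. A} 461 (2005).

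\bibitem{AB05} D.~Aldous and A.~Bandyopadhyay. A survey of max-type recursive distributional equations. \emph{Ann. Appl. Probab.} 15 (2005).

\bibitem{ACCH} D.~Aldous, A.~Contat, N.~Curien and O.~H\'enard. Parking on the infinite binary tree. \emph{Probab. Theory Related Fields} 187 (2023).

\bibitem{BK85} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).

\bibitem{BD97} \'E.~Brunet and B.~Derrida. Shift in the velocity of a front due to a cutoff. \emph{Phys. Rev. E} 56 (1997).

\bibitem{C22} A.~Contat. Sharpness of the phase transition for parking on random trees. \emph{Random Structures Algorithms} 61 (2022), arXiv:2012.00607.

\bibitem{CC25} A.~Contat and N.~Curien. Universality for catalytic equations and fully parked trees. arXiv:2503.17348.

\bibitem{CH22} N.~Curien and O.~H\'enard. The phase transition for parking on Galton--Watson trees. \emph{Discrete Anal.} (2022).

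\bibitem{D13} J.~Ding. Scaling window for mean-field percolation of averages. \emph{Ann. Probab.} 41 (2013).

\bibitem{DG15} J.~Ding and S.~Goswami. Percolation of averages in the stochastic mean field model: the near-supercritical regime. \emph{Electron. J. Probab.} 20 (2015).

\bibitem{DSW} J.~Ding, N.~Sun and D.~B.~Wilson. Supercritical minimum mean-weight cycles. arXiv preprint (2015).

\bibitem{GP19} C.~Goldschmidt and M.~Przykucki. Parking on a random tree. \emph{Combin. Probab. Comput.} 28 (2019).

\bibitem{J99} S.~Janson. One, two and three times $\log n/n$ for paths in a complete graph with random weights. \emph{Combin. Probab. Comput.} 8 (1999).

\bibitem{MW13} C.~Mathieu and D.~B.~Wilson. The min mean-weight cycle in a random network. \emph{Combin. Probab. Comput.} 22 (2013).

\bibitem{Wid} D.~V.~Widder. \emph{The Laplace Transform}. Princeton University Press, 1941.

\end{thebibliography}

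\end{document}
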